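\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\bd}{\mathbf d}
\newcommand{\leqs}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
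\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Loj}{{\L}ojasiewicz}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[Yang--Mills singularities in dimension five]{Singularities of Yang--Mills connections in dimension five and {\L}ojasiewicz inequalities near bubble trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of a stationary Yang--Mills connection on a five-manifold is countable. This confirms Tian's codimension five conjecture in the lowest dimension in which singularities occur. We also prove that such a connection has a unique tangent cone at every point, even if curvature concentrates along rays.

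Neither result requires minimality, pointwise curvature bounds or analyticity of the metric. The proofs are based on a \Loj{} inequality on $S^4$ which holds near arbitrary bubble trees, under hypotheses that are weak enough to be verified on spherical slices.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$ and let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\mathfrak g$. A connection $A$ on a principal $G$-bundle is called Yang--Mills if it is a critical point of
$$E(A):=\frac12\int|F_A|^2\,dv_g,$$
that is, if $d_A^*F_A=0$. Such connections can be singular if $n\geq5$.

Following Tian \cite{Tian}, we consider Yang--Mills connections of locally finite energy which are defined and smooth outside a closed set of locally finite $(n-4)$-dimensional Hausdorff measure. We call them \emph{stationary} if
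\begin{equation}\label{eq:stat}
\int_M\langle S_A,\na X\rangle\,dv_g=0,\qquad S_A(X,Y):=\tfrac12|F_A|^2g(X,Y)-\langle\iota_XF_A,\iota_YF_A\rangle,
\end{equation}
for all compactly supported smooth, and hence also Lipschitz, vector fields $X$. By Price's monotonicity formula \cite{Price} the scaled energies
$$\theta(p,r):=\frac12r^{4-n}\int_{B_r(p)}|F_A|^2\,dv_g$$
are locally bounded and converge to a density $\Theta(p)$ as $r\to0$.

The regularity theorems of Uhlenbeck and Nakajima \cite{Nakajima} and of Tao and Tian \cite{TaoTian} provide $\eps_0>0$ with the following property. If $r$ is small and $\theta(p,r)\leq\eps_0$, then $A$ extends smoothly over $B_{r/2}(p)$ in a suitable gauge, and there
\begin{equation}\label{eq:epsreg}
r^{2+j}|\na^jF_A|\leq C_j\,\theta(p,r)^{1/2},\qquad j\geq0.
\end{equation}
The set of non-removable singularities is therefore $\Sing(A)=\{\Theta\geq\eps_0\}$. It is closed and has vanishing $(n-4)$-dimensional measure.

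Two basic questions go back to \cite{Tian}. The first is the conjecture that $\Sing(A)$ has Hausdorff codimension at least five. The second is whether the tangent cones, obtained by rescaling $A$ at a point along a sequence of radii, are independent of the sequence. In both cases the obstacle is bubbling. The rescaled connections may lose energy along a cone of codimension four, so a tangent cone consists of a connection together with a defect measure. In particular, the tangent connection at a singular point might be flat, which prevents the usual dimension reduction.

For $n=5$ the theory above allows $\Sing(A)$ to have any dimension up to one. Petrache and Rivi\`ere \cite{PR} proved that minimisers have isolated singularities. Uniqueness of tangent cones was proved by Yang \cite{Yang} at isolated singularities with $|F_A|\leq Cr^{-2}$, and by Caniato and Parise \cite{CP} for certain almost minimising connections. No energy is lost in either of these situations. For stationary harmonic maps, counterexamples to the corresponding codimension conjecture have recently been given by Jiang, Li and Yu \cite{JLY}.

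We answer both questions in dimension five.

\begin{thm}\label{thm:sing}
The singular set of a stationary Yang--Mills connection $A$ on a smooth Riemannian five-manifold is countable. In particular, it has Hausdorff codimension at least five.

More precisely, for every compact set $M_0\subset M$ there is $\delta>0$ such that each singular point $p\in M_0$ has a neighbourhood in which all other singular points $q$ satisfy $\Theta(q)\leq\Theta(p)-\delta$.
\end{thm}

\begin{thm}\label{thm:cone}
Let $A$ be a stationary Yang--Mills connection on a smooth Riemannian five-manifold. Then $\Theta$ takes only finitely many values on each compact set, and for every $p\in M$ and small $r_0>0$
\begin{equation}\label{eq:length}
\int_0^{r_0}\Big(\int_{\partial B_r(p)}|\iota_{\partial_r}F_A|^2\Big)^{1/2}\frac{dr}r<\infty.
\end{equation}
The tangent cone at $p$ is unique. That is, there are a smooth Yang--Mills connection $A_\infty$ on the unit sphere $S^4\subset T_pM$, a finite set $\Sigma\subset S^4$ and numbers $m_x\geq0$ such that, as $r\to0$,
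\begin{enumerate}
\item the restrictions of $A$ to $\partial B_r(p)$ converge in radial gauge to $A_\infty$, smoothly on compact subsets of $S^4\setminus\Sigma$;
\item the rescaled energy measures converge to the cone over $\frac12|F_{A_\infty}|^2dv+\sum_{x\in\Sigma}m_x\delta_x$.
\end{enumerate}
\end{thm}

\begin{rmk}
The same proof gives uniqueness of the tangent cone at infinity for stationary connections on $\R^5$ with $\sup_r\theta(0,r)<\infty$. We do not decide whether singular points of lower density can accumulate at a singular point, and we make no claim for $n\geq6$.
\end{rmk}

Since the work of Simon \cite{Simon}, uniqueness of tangent cones has been approached through \Loj{} inequalities for the energy on the link. In our setting the restrictions of $A$ to small spheres are close only to a bubble tree, where Simon's inequality does not apply.

For harmonic maps, \Loj{} inequalities near bubble trees were obtained by Topping \cite{Topping} and Waldron \cite{WaldronS2} for maps between two-spheres. Rupflin \cite{Rupflin,Rupflin2} treated classes of trees with a single bubble in general targets, building on her work with Malchiodi and Sharp \cite{MRS}. We take from \cite{MRS,Rupflin} the strategy of comparing almost critical points with a non-compact, finite dimensional family of glued configurations. In gauge theory such reductions go back to Taubes \cite{Taubes}.

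In \cite{Rupflin} the leading term in the expansion of the energy has a sign. As we have no information on the bubbles, we instead expand the energy of each neck to all orders and prove that the resulting class of functions is quasianalytic. The tension of a spherical slice is also not controlled in $L^2$. We therefore work with a weaker, scale invariant norm and complement it by an approximate Pohozaev identity.

Theorem \ref{thm:sing} requires a second argument. Two nearby singular points of almost equal density have to be joined by a thin tube of bubbles whose width vanishes at both ends. Stationarity makes the second moment of the energy almost convex along this tube, and we show that this contradicts a Hardy inequality. To control the errors we cut off at the geometric mean of the width of the tube and the distance to its ends. This choice is inspired by Waldron's proof of long-time existence for Yang--Mills flow \cite{WaldronYM}.

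In Section \ref{sec:def} we state the \Loj{} inequality. It is proved in Sections \ref{sec:neck} and \ref{sec:proof}, using a finite dimensional result that is established in Appendix \ref{app}. Theorems \ref{thm:cone} and \ref{thm:sing} are then proved in Sections \ref{sec:cone} and \ref{sec:sing}.

\section{Definition of almost Yang--Mills connections}\label{sec:def}

Fix $\eps_1>0$ and constants $C_j$, $j\geq0$. For a smooth connection $A$ on a $G$-bundle over the round sphere $S^4$ we consider the energy scale
$$r_A(x):=\sup\Big\{r\leq1:\int_{B_r(x)}|F_A|^2\leq\eps_1\Big\}.$$
In dimension four $S_A$ is trace free. Hence $\int\langle S_A,\na V\rangle$ is conformally invariant and involves only the symmetric trace free part $\na^\circ V$ of $\na V$.

\begin{defn}\label{def:almost}
We say that $A$ is \emph{$\eta$-almost Yang--Mills} if the following hold.
\begin{enumerate}
\item[(i)] $r_A^{2+j}|\na^jF_A|\leq C_j$ for all $j\geq0$.
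\item[(ii)] $|dE(A)B|\leq\eta\big(\|d_AB\|_{L^2}+\|r_A^{-1}B\|_{L^2}\big)$ for all variations $B$.
\item[(iii)] If $\rho\in(0,1]$, $\rho^{-1}|V|+|\na V|\leq1$ and $\na^\circ V$ is supported in $\{r_A\geq\rho\}$, then
$$\Big|\int\langle S_A,\na V\rangle\Big|\leq\eta^2+\eta\,\big\|(\rho^{-1}|V|+|\na^\circ V|)F_A\big\|_{L^2}.$$
\end{enumerate}
\end{defn}

By density, (ii) holds whenever $B$ and $d_AB$ are in $L^2$. For small $s>0$ we set $L_1(s)=\log\frac1s$, $L_{k+1}=\log L_k$ and
$$\Gamma_k(s):=s\,L_1(s)\cdots L_{k-1}(s)\,L_k(s)^2,\qquad\Gamma_k(0):=0.$$
Near $0$ these functions are increasing and subadditive, and
\begin{equation}\label{eq:Gamma}
(1/L_k)'=1/\Gamma_k,\qquad\Gamma_{k+1}=o(\Gamma_k).
\end{equation}
Multiplicative constants can thus always be absorbed by increasing $k$.

\begin{thm}\label{thm:loj}
For every $\Lambda$ there are a finite set $\Xi\subset\R$, $k\in\N$ and $\eta_0>0$ such that every $\eta$-almost Yang--Mills connection on $S^4$ with $E(A)\leq\Lambda$ and $\eta\leq\eta_0$ satisfies
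$$\dist(E(A),\Xi)\leq\Gamma_k^{-1}(\eta).$$
\end{thm}

For exact solutions this is a statement about the discreteness of the energy spectrum. Such a statement is asserted in the preprint \cite{Feehan}, which we do not use, and was proved in a low energy range by Waldron and Yin \cite{WY}. Our applications depend on the integrability of $1/\Gamma_k$.

\section{Properties of the energy on long necks}\label{sec:neck}

\subsection{Choice of gauge}
A \emph{neck field} on $I\times S^3$ is a $\mathfrak g$-valued one-form $A=a+\phi\,dt$ for which each $a(t)$ is coclosed and each $\phi(t)$ has mean zero. We write $d$ for the exterior derivative on $S^3$ and $\|\cdot\|$ for the norm of $L^2(S^3)$. Then
$$F_A=\bd A+\tfrac12[A\wedge A],\qquad\bd A=dt\wedge(\partial_ta-d\phi)+da,$$
and $\|\bd A\|^2=\|\partial_ta\|^2+\|d\phi\|^2+\|da\|^2$.

On coclosed one-forms $D=(d^*d)^{1/2}$ has the eigenvalues $2,3,4,\dots$. In particular $\|a\|\leq\frac12\|da\|$ and $\|A\|_{H^1(S^3)}\leqs\|\bd A\|$. If $1\leq|I|\leq2$, then $\sup_I\|a\|_{H^{1/2}}^2\leqs\int_I(\|da\|+\|\partial_ta\|)\|da\|$. Since $H^{1/2}\subset L^3$ and $H^1\subset L^6$, this gives
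\begin{equation}\label{eq:product}
\|[A\wedge B]\|_{L^2(I\times S^3)}\leqs\|\bd A\|_{L^2(I\times S^3)}\|\bd B\|_{L^2(I\times S^3)}.
\end{equation}

\begin{lemma}\label{lem:gauge}
A smooth connection on $I\times S^3$ with $\sup|F_A|$ small is gauge equivalent to a smooth neck field which satisfies $\|F_A-\bd A\|\leqs\sup_{S^3}|F_A|\,\|F_A\|$ for each $t$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.5]{Uhlenbeck}, each sphere carries a gauge with $d^*a=0$ and $\sup|a|\leqs\sup|F_A|$, and this gauge is unique up to a constant element of $G$. The implicit function theorem allows us to choose it smoothly in $t$. A gauge transformation depending only on $t$ then removes the mean of $\phi$. The estimate follows from $\|[A\wedge A]\|\leqs\sup|a|\,\|\bd A\|$.
\end{proof}

\subsection{Expansion of the energy}
We call an open subset of $\C$ \emph{wide} if for every $R$ it contains a half-strip $\{\Rea T>C_R,\ |\Ima T|<R\}$.

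\begin{defn}\label{def:W}
The class $\cW$ consists of the holomorphic maps $w$ from a wide set to the complexification of a real Banach space which are real on the real axis and have the following property. There are polynomials $w_l$ and a constant $C$ such that, on one wide set and for all $N\geq1$,
\begin{equation}\label{eq:W}
\Big\|w(T)-\sum_{1\leq l<N}w_l(T)e^{-lT}\Big\|\leq|NT|^{CN}|e^{-NT}|.
\end{equation}
\end{defn}

After increasing $C$ we also have $\|w_l(T)\|\leq|lT|^{Cl}$. The class contains $e^{-T}$. It is closed under direct sums, under multiplication by $T$ and, by Cauchy's estimate, under differentiation.

Let $\cB$ be the space of pairs $b=(b_0,b_1)$ of coclosed $\mathfrak g$-valued one-forms in $H^{1/2}(S^3)$. On an interval $[0,\ell]$ we use the weight $\om(s)=e^{\min(s,\ell-s)}$.

\begin{lemma}\label{lem:neck}
There is a ball around $0$ in $\cB$ such that for $b$ in this ball and $T>4$ there is a neck field $A^\sharp$ on $[0,T]\times S^3$ with the following properties. It has the boundary values $(a(0),a(T))=b$, it is critical for $E$ among such neck fields, and $\|\om\,\bd A^\sharp\|_{L^2}\leqs\|b\|_\cB$. Its energy is
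$$W(b,T)=W_\infty(b)+w(T)(b),$$
where $W_\infty$ and $w(T)$ lie in the Banach space of bounded holomorphic functions on the complexified ball, and $w\in\cW$. The Hessian of $W_\infty$ is uniformly positive on the real ball.
\end{lemma}

\begin{proof}
\step{Step 1: Necks of complex length.}
Let $\Omega=\{\Rea T>4,\ |\Ima T|<e^{\Rea T/4}\}$. For $T\in\Omega$ and $\ell=\Rea T$, we join $0$ to $T$ by the path $\tau:[0,\ell]\to\C$ with $\tau'=1+i\kappa\om^{1/2}$, where $\kappa\in[-1,1]$ is constant.

We consider complex neck fields on $[0,\ell]\times S^3$. In the energy we replace $\partial_t$ by $\partial_\tau=(\tau')^{-1}\partial_s$, integrate against $d\tau=\tau'ds$ and extend the inner product bilinearly. Set $\|A\|_\pm^2=\int\om^{\pm2}\|\bd A\|^2ds$ and $Q(A,B)=\int\langle\bd A,\bd B\rangle\,d\tau$. Since $\Rea\tau'=1$, $|\om'|\leq\om$ and $\|a\|\leq\frac12\|da\|$, we have
$$\Rea Q(A,\om^2\bar A)=\|A\|_+^2+2\Rea\int\om\om'\langle\partial_\tau a,\bar a\rangle\,ds\geq\tfrac12\|A\|_+^2,$$
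while $\|\om^2\bar A\|_-\leqs\|A\|_+$. On fields with zero boundary values, the Lax--Milgram theorem therefore solves $Q(A,\cdot)=l$ uniquely. The norm $\|A\|_+$ is bounded, uniformly in $T$, by the norm of $l$ with respect to $\|\cdot\|_-$.

The estimate \eqref{eq:product} now holds with the additional factor $\sup_I|\tau'|^{1/2}$. As $|\tau'|^{3/2}\om^{-1}$ and $|\tau'|^2\om^{-2}$ are bounded, the quadratic and cubic terms of $dE(A)B$ are multilinear forms bounded by $C\prod\|A_i\|_+\|B\|_-$. We extend $b$ by cutting off $e^{-sD}b_0$ and $e^{-(\ell-s)D}b_1$ within distance one of the ends. The contraction principle then yields $A^\sharp$, holomorphically in $b$, on a ball that is independent of $T\in\Omega$. The energy $W(b,T)$ is uniformly bounded there. After halving the ball, its homogeneous parts satisfy $|W_k(b,T)|\leqs2^{-k}$.

\step{Step 2: The form of $W_k$.}
Let $b$ be a finite sum of eigenforms; products of such forms are again of this type. We claim that the part of $A^\sharp$ of degree $k$ in $b$ is a finite sum of eigenforms with coefficients
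$$\tau^iT^je^{l\tau}p(e^{-T}),\qquad i+j\leq k-1,\quad l\in\Z,$$
where $p$ is holomorphic on the punctured unit disc.

Indeed, this part solves linear equations for $(-\partial_\tau^2+D^2)a$ and $\Delta_{S^3}\phi$. By induction the right hand sides have this form with $i+j\leq k-2$. As the eigenvalues $\nu$ of $D$ are non-zero integers, there is a particular solution whose degree is larger by at most one. Its boundary values are corrected with $\sinh(\nu\tau)/\sinh(\nu T)$ and $\sinh(\nu(T-\tau))/\sinh(\nu T)$, and uniqueness gives the claim. Integrating, we find that
$$W_k(b,T)=P(e^{-T},T),$$
where $P(\la,L)$ is holomorphic for $0<|\la|<1$ and is a polynomial of degree at most $k$ in $L$.

\step{Step 3: Interpolation.}
For small $\la$ let $T_0=-\log\la$, with $|\Ima T_0|\leq\pi$, and let $J=\lfloor|\la|^{-1/4}/10\rfloor$. The polynomial $q(s)=P(\la,T_0+2\pi is)$ is bounded by $C2^{-k}$ at the integers in $[-J,J]$. Markov's inequality gives $\sup|q'|\leq k^2J^{-1}\sup|q|$ on this interval. If $J\geq k^2$, we deduce that $\sup|q|\leqs2^{-k}$. Iterating Markov's inequality in the Taylor series of $q$ then gives $|q(s)|\leqs2^{-k}e^{k^2|s|/J}$ for all $s\in\C$. Hence, for a large constant $C_*$,
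$$|P(\la,L)|\leqs2^{-k}\quad\text{whenever }0<|\la|\leq r_*:=\big(C_*k(1+|L|)\big)^{-12}.$$

It follows that $P=\sum_{l\geq0}P_l(L)\la^l$ with $|P_l(L)|\leqs2^{-k}r_*^{-l}$. In particular $P_0$ is constant and $\deg P_l\leq12l$. For $T\in\Omega$ we obtain
$$\Big|W_k(b,T)-\sum_{l<N}P_l(T)e^{-lT}\Big|\leqs2^{-k}|CkT|^{12N}|e^{-NT}|.$$
Here we sum the tail if $|e^{-T}|\leq r_*/2$, and otherwise estimate each term on the left separately. These bounds, and holomorphy in $T$, extend to all $b$ by density. Summing over $k$ and using $\sum_k2^{-k}k^{12N}\leq(CN)^{12N}$ gives \eqref{eq:W}.

Finally, the quadratic part of $W_\infty$ is $\frac12(\|D^{1/2}b_0\|^2+\|D^{1/2}b_1\|^2)$. Its Hessian is therefore uniformly positive on a smaller ball.
\end{proof}

The expansions in \eqref{eq:W} are not known to converge, so the classical inequality of \Loj{} is not available. We will use the following substitute, which is proved in Appendix \ref{app}.

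\begin{thm}\label{thm:finite}
Let $w_1,\dots,w_m\in\cW$, let $\Psi$ be real analytic near $0$ with $\Psi(0)=0$, and set $f(x,T)=\Psi(x,w_1(T_1),\dots,w_m(T_m))$ for $x\in\R^n$. Then there is $k$ such that, for small $x$ and large $T_j$,
$$\Gamma_k(|f|)\leq|\partial_xf|+\sum_jT_j^2|\partial_{T_j}f|.$$
\end{thm}

\section{Proof of Theorem \ref{thm:loj}}\label{sec:proof}

As $[0,\Lambda]$ is compact, it suffices to find for each $E_0$ a number $k$ such that $\Gamma_k(|E(A)-E_0|)\leq\eta$ whenever $E(A)$ is close to $E_0$. If there is no such $k$, then there are $\eta_i$-almost Yang--Mills connections $A_i$ with $E(A_i)\to E_0$ such that, for every $k$,
\begin{equation}\label{eq:contra}
\eta_i<\Gamma_k(|E(A_i)-E_0|)\quad\text{for all large }i.
\end{equation}
In particular $\eta_i\to0$. We pass to subsequences without comment and mostly drop the index $i$. All constants are independent of $i$.

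\step{Step 1: Decomposition of the sphere.}
Fix a small $\eps\in(0,\eps_1/2)$. We construct a rooted tree in which each vertex $v$ carries a measure $\nu_v$. At the root, $\nu_v$ is the limit of the measures $|F_A|^2dv$, we set $r_v=1$, and near each atom we use stereographic coordinates $y$ centred at this atom. Every other vertex has centres $a_v$ and scales $r_v$, which depend on $i$, and $\nu_v$ is the limit of these measures on $B_2$ in the coordinate $(y-a_v)/r_v$.

The children $e$ of $v$ correspond to the atoms $q_e$ of $\nu_v$ of mass $m_e\geq\eps$. In the coordinate of $v$ we choose small disjoint balls $\bar B_{4\sigma_e}(q_e)$ of $\nu_v$-mass less than $m_e+\eps/2$. We let $B_{r_e/4}(a_e)$ be a smallest ball inside this one on which $\int|F_A|^2=m_e-\eps/2$. The position of $a_e$ in the coordinate of $v$ is then $q_e+\xi_e$ with $\xi_e\to0$, and
$$T_e:=\log(\sigma_er_v/r_e)\to\infty.$$
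The annulus $r_e/4\leq|y-a_e|\leq3\sigma_er_v$ has mass less than $\eps$, also in the limit. The atoms of $\nu_e$ of mass at least $\eps$ thus lie in $\bar B_{1/4}$. By minimality of $r_e$ they have mass at most $m_e-\eps/2$, so the construction terminates.

We identify the neck $r_e\leq|y-a_e|\leq\sigma_er_v$ conformally with $[0,T_e]\times S^3$, with $t=0$ at the outer end. Let $X_v$ be $S^4$, respectively $\bar B_1$, with the balls $B_{\sigma_e}(q_e)$ removed. We identify $X_v$ with the corresponding region between the necks through $\varphi_\xi=\mathrm{id}+\sum\chi_e\xi_e$. Here $\chi_e$ is a fixed cut-off function which equals $1$ on $B_{2\sigma_e}(q_e)$ and is supported in $B_{3\sigma_e}(q_e)$.

By construction $r_A\geq cr_v$ near $X_v$. On the necks we have $r_A\geq c|y-a_e|$ with a universal constant $c$.

\step{Step 2: Gauge fixing.}
By (i) and interpolation, $\sup|F_A|$ is small on the cylinders. Lemma \ref{lem:gauge} represents $A$ there by neck fields with $\|\bd A\|_{L^2}\leqs\sqrt\eps$.

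On $X_v$, property (i) gives smooth convergence modulo gauge. The boundary values of the neck fields are bounded in every $C^j$ by elliptic regularity, so the transition functions on $\partial X_v$ also converge smoothly. After a further gauge transformation, the trivialisations induced by the necks are thus a fixed trivialisation over $\partial X_v$, and $A|_{X_v}=A_v+u_v$ with $A_v$ fixed and $u_v\to0$ smoothly.

The operator $d_{A_v}^*d_{A_v}$ is invertible under Dirichlet conditions. By the implicit function theorem we can therefore arrange that $d_{A_v}^*u_v=0$ without changing the trivialisation of the boundary. If there are no necks, we use the usual Coulomb slice instead. Hence $u=(u_v)$ tends to zero in the Hilbert space
$$H=\Big\{u\in\bigoplus_vH^1(X_v):\ d_{A_v}^*u_v=0,\ u_v|_{T\partial X_v}\text{ is coclosed}\Big\}.$$

\step{Step 3: The glued energy.}
Let $b_e(u)\in\cB$ be the boundary values which the connections $A_v+u_v$ induce on the neck $e$, and define
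$$\cE(u,\xi,T):=\sum_vE\big(A_v+u_v;X_v,\varphi_\xi^*g\big)+\sum_eW(b_e(u),T_e).$$
The first sum is polynomial in $u$ and analytic in $\xi$. By Lemma \ref{lem:neck}, $\cE$ is thus an analytic function of $(u,\xi,(w(T_e))_e)$ near $0$. We claim that, at the parameters of $A$,
\begin{equation}\label{eq:glued}
|E(A)-\cE|\leqs\eta^2,\qquad\|d_u\cE\|+|\partial_\xi\cE|+\sum_eT_e^2|\partial_{T_e}\cE|\leqs\eta.
\end{equation}

On a neck, let $A^\sharp$ be the field of Lemma \ref{lem:neck} with the boundary values of $A$, and let $B=A-A^\sharp$. Both fields are small, so \eqref{eq:product} and (ii) give
$$\tfrac12\|\bd B\|_{L^2}^2\leq dE(A)B-dE(A^\sharp)B=dE(A)B\leqs\eta\|\bd B\|_{L^2}.$$
Therefore
\begin{equation}\label{eq:sharp}
\|\bd B\|_{L^2}+\|F_A-F_{A^\sharp}\|_{L^2}\leqs\eta.
\end{equation}
As $A^\sharp$ is critical, the first estimate in \eqref{eq:glued} follows.

Given $u'\in H$, we extend its boundary values into the necks as in the proof of Lemma \ref{lem:neck}, and call the result $B'$. The tangential traces match, so $d_AB'\in L^2(S^4)$. Criticality of $A^\sharp$ and \eqref{eq:sharp} give $d_u\cE\,u'=dE(A)B'+O(\eta\|u'\|_H)$. By (ii) this is $O(\eta\|u'\|_H)$.

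Each component of $\partial_\xi\cE$ equals $\int\langle S_A,\na V\rangle$, where $V$ is a translation of size $r_v$ that is cut off inside $X_v$. Property (iii) with $\rho=cr_v$ bounds this by $C\eta$.

Next we lengthen a neck by $t\mapsto t+s\chi(t)$, where $\chi$ increases from $0$ to $1$ on $[T/2,T/2+1]$. This preserves the class of neck fields and their boundary values. Hence $\partial_TW=\int\langle S_{A^\sharp},\na V\rangle$ for $V=\chi\partial_t$. On the support of $\chi'$ we have $\|F_{A^\sharp}\|_{L^2}\leqs e^{-T/2}$. Replacing $A^\sharp$ by $A$ thus causes an error $O(\eta^2+\eta e^{-T/2})$.

The field $V$ extends as a dilation over the region inside the neck, and we apply (iii) with $\rho=ce^{-T/2}\sigma_er_v$. On the neck $\rho^{-1}|V|+|\na^\circ V|\leqs e^{-T/2}\om$, and further inside this quantity is $O(e^{-T/2})$. It is also bounded. Lemma \ref{lem:neck} and \eqref{eq:sharp} therefore give
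$$|\partial_T\cE|\leqs\eta^2+\eta e^{-T/2}.$$
As $w'\in\cW$, we also have $|\partial_T\cE|\leqs e^{-T/2}$. Using the first bound if $\eta\leq e^{-T/4}$ and the second otherwise, we get $|\partial_T\cE|\leqs e^{-T/4}\eta$. This proves \eqref{eq:glued}.

\step{Step 4: Reduction to finite dimensions.}
By \eqref{eq:glued}, we have $\cE=E_0$ and $d_u\cE=0$ at the limit $(u,\xi,T)=(0,0,\infty)$. Up to a compact term, the Hessian in $u$ at this point is at least $\sum\|du_v\|_{L^2}^2+c\sum\|u_v|_{T\partial X_v}\|_{H^{1/2}}^2$. Gaffney's inequality
$$\|u\|_{H^1}\leqs\|du\|_{L^2}+\|d^*u\|_{L^2}+\|u\|_{L^2}+\|u|_{T\partial X_v}\|_{H^{1/2}}$$
shows that it is a self-adjoint Fredholm operator on $H$.

We write $u=x+u^\perp$, with $x$ in its kernel. The analytic implicit function theorem solves $d_{u^\perp}\cE=0$ by $u^\perp=\Upsilon(x,\xi,(w(T_e))_e)$, and $\|u^\perp-\Upsilon\|_H\leqs\|d_u\cE\|$ for all nearby parameters. The function
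$$f(x,\xi,T):=\cE(x+\Upsilon,\xi,T)-E_0$$
has the form required in Theorem \ref{thm:finite}. All derivatives in \eqref{eq:glued}, with their weights, are uniformly Lipschitz in $u$. At the parameters of $A$ we thus have
$$|E(A)-E_0-f|\leqs\eta^2,\qquad|\partial_{x,\xi}f|+\sum T_e^2|\partial_{T_e}f|\leqs\eta.$$
Theorem \ref{thm:finite} gives $\Gamma_k(|E(A_i)-E_0|)\leqs\eta_i$ for some $k$. This contradicts \eqref{eq:contra} for $k+1$.\qed

\section{Uniqueness of tangent cones}\label{sec:cone}

From now on $A$ is stationary on a five-manifold and $F=F_A$. Constants may depend on $A$ and on a compact set $M_0$, but not on the point $p\in M_0$.

In polar coordinates about $p$, with $r=e^{-t}$, we have $g=r^2(dt^2+g_t)$. Here $g_t$ differs from the round metric by $O(r^2)$ in every $C^j$. We write $F=dt\wedge\dot A+F_t$, where $F_t$ is the curvature of the slice $A_t$. In this section $\|\cdot\|$ is the norm of $L^2(S^4,g_t)$.

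Testing \eqref{eq:stat} with $e^t\psi(t)\varphi\,\partial_t$, for a function $\varphi$ on $S^4$, shows that $\cH_\varphi:=\frac12\int\varphi(|F_t|^2-|\dot A|^2)$ is locally absolutely continuous, with
\begin{equation}\label{eq:I}
\cH_\varphi'=-\int\varphi|\dot A|^2-\int\langle\iota_{\na\varphi}F_t,\dot A\rangle+O(r^2)\int|\varphi|\big(|F_t|^2+|\dot A|^2\big).
\end{equation}
Testing with $r\partial_r$, cut off at radius $r$, gives $\cH_1=\theta(p,r)+O(r^2)$. In particular $\|F_t\|^2\leq C+\|\dot A\|^2$. For a suitable $C$, the function $\cH:=\cH_1+Cr^2$ therefore decreases to $\Theta(p)$, and
\begin{equation}\label{eq:mono}
-\cH'\geq\tfrac12\|\dot A\|^2+r^2.
\end{equation}
We set $\eta_j^2:=\cH(j-2)-\cH(j+3)$.

\begin{lemma}\label{lem:slice}
For suitable $\eps_1$ and $C_j$ the following holds. If $\eta_j$ is small, then there is $t\in[j,j+1]$ such that $A_t$ is $C\eta_j$-almost Yang--Mills and $|E(A_t)-\cH(j-2)|\leqs\eta_j^2$.
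\end{lemma}

\begin{proof}
Write $\eta=\eta_j$. At a regular point of the cylinder, let $\varrho\leq1$ be the largest radius of a ball around this point on which $A$ is regular and $|F|\leq\varrho^{-2}$. This is a $1$-Lipschitz function.

In Euclidean space, contracting the equation $\Delta F_{il}=\pm2[F_{ik},F_{kl}]$ with $x^i$ and using $d_A^*F=0$ gives a linear equation for $\iota_xF$. On the cylinder, $\dot A$ accordingly solves a linear elliptic equation with
\begin{equation}\label{eq:jacobi}
|\Delta\dot A|\leqs(1+|F|)|\dot A|+|\na\dot A|+r^2(|F|+|\na F|).
\end{equation}
For $s\leq\varrho/2$, the Caccioppoli inequalities for $\dot A$ and $F$ hence give
\begin{equation}\label{eq:cacc}
s^2\int_{B_{s/2}}|\na\dot A|^2\leqs\int_{B_s}|\dot A|^2+r^4|F|^2.
\end{equation}
Summing over a Whitney cover, we get $\int_j^{j+1}\|\varrho\na\dot A\|^2\leqs\eta^2$.

Almost every slice avoids $\Sing(A)$. By the maximal inequality we can thus choose a regular slice $t\in[j,j+1]$ with
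\begin{equation}\label{eq:good}
\|\varrho\na\dot A(t)\|^2+\sup_{s\leq1}\frac1s\int_{t-s}^{t+s}\|\dot A\|^2\leqs\eta^2.
\end{equation}
Then $\|\dot A(t)\|\leqs\eta$, which gives the claim on the energy.

Let $s=r_{A_t}(x)$ and apply \eqref{eq:I} with a cut-off function for $B_s(x)$. By \eqref{eq:good}, the scaled energy on the five-dimensional ball $B_{s/2}(t,x)$ is at most a universal multiple of $\eps_1$ plus $O(\eta)$. For small $\eps_1$, \eqref{eq:epsreg} yields (i) and $\varrho(t,\cdot)\geq cr_{A_t}$.

The Yang--Mills equation gives $|d_A^*F_t|\leqs|\na\dot A|+|\dot A|$, where the adjoint refers to $g_t$. Together with \eqref{eq:good} this proves (ii) for $g_t$. Passing to the round metric costs $O(r^2)\|d_AB\|$.

Let now $V$ and $\rho$ be as in (iii), and put $P(t')=\int\langle S_{A_{t'}},\na V\rangle$ for $|t'-t|\leq c\rho$. In radial gauge $\partial_tF_t=d_A\dot A$. By \eqref{eq:cacc} and \eqref{eq:good}, the $L^2$ norm of $F_{t'}-F_t$ over $\{r_{A_t}\geq\rho\}$ is $O(\eta)$. Thus
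$$|P(t')-P(t)|\leqs\eta^2+\eta\big\||\na^\circ V|F_t\big\|.$$
Let $\psi$ be a bump function of integral one on this interval. Testing \eqref{eq:stat} with $e^{t'}\psi(t')V$ gives
$$\Big|\int\psi P\Big|\leqs\eta^2+\rho^{-2}\int_{|t'-t|\leq c\rho}\|\dot A\|\,\big\||V|F_{t'}\big\|\,dt'.$$
Finally, let $h$ be the positive part of $\cH_{|V|^2}$, so that $\||V|F_{t'}\|\leqs\sqrt h+\rho\|\dot A\|$. By \eqref{eq:I} and \eqref{eq:good},
$$\sup h\leq h(t)+C\rho^2\eta^2+C\rho\eta\sup\sqrt h.$$
Hence $\sup\sqrt h\leqs\||V|F_t\|+\rho\eta$. These three estimates prove (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Lemma \ref{lem:slice} and Theorem \ref{thm:loj} show, after increasing $k$, that
$$\Gamma_k\big(\dist(\cH(j-2),\Xi)\big)\leq\eta_j$$
whenever $\eta_j$ is small. Letting $j\to\infty$ gives $\Theta(p)\in\Xi$, so $\Theta$ takes finitely many values on $M_0$.

Put $s_j=\cH(j)-\Theta(p)$, and suppose that $s_{j_0-2}$ is small compared with the gaps in $\Xi$. For $j\geq j_0$, \eqref{eq:Gamma} gives
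$$\eta_j\leq\frac{s_{j-2}-s_{j+3}}{\Gamma_k(s_{j-2})}\leq\frac1{L_k(s_{j-2})}-\frac1{L_k(s_{j+3})}.$$
Summing and using \eqref{eq:mono} and \eqref{eq:I}, we obtain, uniformly for $p\in M_0$,
\begin{equation}\label{eq:drift}
\int_{j_0}^\infty\|\dot A\|\,dt\leqs\sum_{j\geq j_0}\eta_j\leqs\frac1{L_k(s_{j_0-2})},\qquad\int_{j_0}^\infty|\cH_\varphi'|\,dt\leqs\frac{\|\varphi\|_{C^1}}{L_k(s_{j_0-2})}.
\end{equation}

The first estimate is \eqref{eq:length}. The second, together with $\int\|\dot A\|^2<\infty$, shows that the rescaled energy measures converge to $dr\otimes\nu$ for a measure $\nu$ on $S^4$.

Let $\Sigma$ be the finite set of atoms of $\nu$ whose mass exceeds a small multiple of $\eps_0$. On compact subsets of $S^4\setminus\Sigma$ and for large $t$, \eqref{eq:epsreg} bounds all derivatives of $F$. The linear equation for $\dot A$ then bounds each derivative of $\dot A$ by a multiple of $\eta_j$ for $t\in[j,j+1]$. As $\sum\eta_j<\infty$, the slices converge smoothly in radial gauge. The limit is Yang--Mills and has finite energy, so it extends over $\Sigma$ by \cite{Uhlenbeck}. This also identifies $\nu$ outside $\Sigma$.
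\end{proof}

\section{The size of the singular set}\label{sec:sing}

\begin{prop}\label{prop:two}
There is $\delta>0$ such that no two singular points $p_0,p_1\in M_0$ at distance $\ell\in(0,\delta^2]$ satisfy
$$\theta(p_i,r)\leq\Theta(p_i)+\delta\quad\text{for all }r\leq\ell/\delta\text{ and }i=0,1.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
We apply the proposition on a compact neighbourhood of $M_0$. Suppose that singular points $q_i\neq p$ with $\Theta(q_i)>\Theta(p)-\delta/2$ converge to $p$. For fixed small $r_1$ we have $\theta(q_i,r_1)\to\theta(p,r_1)$. By monotonicity, $p$ and $q_i$ then violate the proposition for large $i$. This proves the second claim.

It follows that the singular points in $M_0$ whose densities lie in a given interval of length $\delta/4$ form a discrete set. Hence $\Sing(A)$ is countable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
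Suppose that there are such pairs for a sequence $\delta\to0$, and write $o(1)$ for quantities which tend to zero along it. We rescale so that $\ell=1$. Let $(z,y)\in\R\times\R^4$ be Fermi coordinates along the geodesic through $p_0=(0,0)$ and $p_1=(1,0)$, and set
$$\rho=|y|,\qquad d=\min(z,1-z),\qquad Z=\iota_{\partial_z}F.$$
The metric is Euclidean up to $o(1)\rho^2$, with corresponding bounds on its derivatives.

\step{Step 1: The tube between the two points.}
By \eqref{eq:mono}, the contractions of $F$ with the radial fields of $p_0$ and $p_1$ tend to zero in $L^2(B_3)$. The same is thus true of $Z$ and $\iota_yF$. Testing \eqref{eq:stat} with $\varphi(z)\chi(\rho)y$ shows that the energy tends to zero on compact subsets of $\{|z|<2,\ 0<\rho<2\}$. Testing with $\varphi\,\partial_z$ shows that the limit measure is a constant multiple of length on the axis. This constant is at least $\eps_0/2$, since $p_0$ is singular.

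We apply \eqref{eq:drift} at $p_0$ and $p_1$, with functions $\varphi$ which vanish near the two directions of the axis. It shows that the scaled energy away from the axis is $o(1)$ at all smaller scales as well. By \eqref{eq:epsreg} there is hence $\eps=o(1)$ such that $A$ is regular and
\begin{equation}\label{eq:outer}
|F|\leq\eps d^{-2}\quad\text{on }\{0<z<1,\ \eps d\leq\rho\leq d\}.
\end{equation}

We divide $(0,1)$ into dyadic intervals $I_j$, $j\in\Z$, of length $d_j$, so that $d_j\leq d\leq2d_j$ on $I_j$. Fix a small constant $\eps_2>0$. Let $\la_j$ be the largest value of $\rho\leq d$ over $I_j$ at a point which is singular or has $\rho^2|F|\geq\eps_2$, and let $\la_j=0$ if there is no such point. Then $\la_j\leq2\eps d_j$.

Let $\phi_j$ be smooth functions with $\phi_j\geq1$ on $I_j$, $\phi_j\sim4^{-|i-j|}$ on $I_i$ and $d|\phi_j'|\leqs\phi_j$. The width $\la:=d\sum_j\phi_j\la_j/d_j$ satisfies $\la\geq\la_j$ on $I_j$, and
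\begin{equation}\label{eq:width}
\la\leqs\eps d,\qquad|\la'|\leqs\la/d,\qquad\cL:=\int_0^1\frac{\la^2}{d^2}\,dz\leqs\sum_j\frac{\la_j^2}{d_j}.
\end{equation}

\step{Step 2: A first decay estimate.}
Fix $j$ and rescale so that $d_j=1$. Let $I'\subset I''$ be the neighbourhoods of $I_j$ of radius $\frac1{10}$ and $\frac15$, and let $\bar\la=\sup_{I''}\la$.

The equations $d_AF=0$ and $d_A^*F=0$ express each component of $\na_1F$ as a sum of at most three other components of $\na F$, and no component is used twice. Thus $|\na F|^2\geq\frac43|\na|F||^2$. By the Bochner formula, $u=|F|^{2/3}$ therefore satisfies
\begin{equation}\label{eq:kato}
\Delta u\geq-C(|F|+o(1))\,u
\end{equation}
weakly on the regular set.

For $z_0\in I'$ we consider
$$b=\bar\la^{1/3}\rho^{-5/3}+4\rho^{-1}+(z-z_0)^2\rho^{-4/3}\quad\text{on }\{|z-z_0|\leq\tfrac1{10},\ \bar\la<\rho\leq\tfrac12\}.$$
Here $\Delta b\leq-c\rho^{-2}b$ and $|F|\leq\eps_2\rho^{-2}$, while $u\leqs\eps_2^{2/3}b$ on the boundary. The maximum principle for $u/b$ gives, with a universal constant,
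\begin{equation}\label{eq:decay}
\rho^2|F|\leq C\eps_2\big((\bar\la/\rho)^{1/2}+\rho^{1/2}\big)\quad\text{for }z\in I',\ \bar\la<\rho\leq\tfrac12.
\end{equation}
If all $\la_j$ were zero, this would hold with every small positive number in place of $\bar\la$. The energy near the axis would then be $O(\eps_2^2)$, contrary to Step 1. Hence $\la>0$ on $(0,1)$, and $\cL>0$.

\step{Step 3: Consequences of stationarity.}
Let $K$ be a large constant. All implicit constants below are independent of $K$. Let $\chi=\chi_0(\rho/(K\sqrt{\la d}))$, where $\chi_0$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Set
$$\cD=\int\chi|Z|^2,\qquad\cQ=\int\chi\frac{\rho^2}{d^2}|F|^2,\qquad\cR=\int_{\{K\sqrt{\la d}\leq\rho\leq2K\sqrt{\la d}\}}|F|^2.$$
For small $\delta$ we have $\rho\leq d/4$ on the support of $\chi$, and $|\na\chi|\leqs1/\rho$. We claim that
\begin{equation}\label{eq:hardy}
\cD+\cQ+\cL\leqs\cR.
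\end{equation}

We test \eqref{eq:stat} with three Lipschitz vector fields, extended by zero for $z\notin(0,1)$. In the Euclidean metric, $S_A(\partial_z,\partial_z)=\frac12|F|^2-|Z|^2$ and the trace of $S_A$ over the $y$-directions is $|Z|^2$. The mixed components are bounded by $|Z||F|$.

The field $\chi y$ gives
$$\cD\leq C\cR+o(1)\cQ.$$
Next let $\psi'=d^{-2}$ and $\psi(\frac12)=0$, so that $|\psi|\leq1/d$. The field $\psi\chi\rho^2\partial_z$ gives
$$\cQ\leqs\cD+\sqrt{\cD\cQ}+\cR+o(1)\cQ.$$
Together these show that $\cD+\cQ\leqs\cR$.

If $\la_j>0$, let $(z_j,y_j)$ be a point at which it is attained. By \eqref{eq:epsreg}, the ball of radius $\la_j/4$ about this point has energy at least $c\la_j$. We use the field $\psi\chi\min(\rho,\la_j)^2\partial_z$, where now $\psi$ has compact support and
$$\psi'=\la_j^{-1}\mathbf 1_{\{|z-z_j|\leq\la_j/2\}}-d_j^{-1}\mathbf 1_{I_j}.$$
Since $|\psi|\leq1$, this gives
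$$\la_j^2\leqs\int\chi\Big(\la_j|Z|^2+\frac{\rho^2}{d_j}|F|^2+\rho|Z||F|\Big)+\la_j\int_{\{\na\chi\neq0\}}|F|^2,$$
where we integrate over $z\in I_{j-1}\cup I_j\cup I_{j+1}$. We divide by $d_j$, sum over $j$ and use \eqref{eq:width}. This yields $\cL\leqs\cD+\cQ+\cR$, and \eqref{eq:hardy} follows.

\step{Step 4: Outward decay.}
We return to the normalisation of Step 2. Let $\psi(z)$ be a cut-off function which is supported in $I'$ and equals $1$ on $I_j$. With $y=\rho\vartheta$, set
$$m(\rho)^2=\rho^4\int_{I'\times S^3}\psi^6|F|^2\,dz\,d\vartheta.$$
We claim that
\begin{equation}\label{eq:outward}
m(\rho)\leq C\frac{\rho_0}\rho\,m(\rho_0)+o(1)\rho^2\quad\text{for }\bar\la<\rho_0\leq\rho\leq\tfrac12.
\end{equation}

Write the volume form as $\sigma\rho^3d\rho\,dz\,d\vartheta$, where $\sigma=1+O(\rho^2)$. Let $v=\sigma^{1/2}u$, $U=(\int\psi^6v^3dz\,d\vartheta)^{1/3}$ and $\Delta_\rho=\partial_\rho^2+\frac3\rho\partial_\rho$. The radial part of $\sigma^{1/2}\Delta u$ is $\Delta_\rho v+O(v)$.

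We multiply \eqref{eq:kato} by $\sigma^{1/2}\psi^6v^2$ and integrate over $I'\times S^3$. After an integration by parts, the tangential part of the Laplacian contributes at most $C\int\psi^4v^3\leqs U^2\sup u$. By convexity of the norm, $\int\psi^6v^2\Delta_\rho v\leq U^2\Delta_\rho U$. Thus, in the weak sense,
$$\Delta_\rho U\geq-C\,U\sup|F|-C\sup u,$$
with suprema over $I'\times S^3$. (Zeros of $F$ are handled by first working with $(|F|^2+s)^{1/3}$, which also satisfies \eqref{eq:kato}, and letting $s\downarrow0$.)

By \eqref{eq:decay} and \eqref{eq:outer},
$$\int_{\bar\la}^{1/2}\rho\sup|F|\,d\rho\leq C\eps_2,\qquad U(\tfrac12)+\int_{\bar\la}^{1/2}\rho\sup u\,d\rho=o(1).$$
The Green's kernel of $\Delta_\rho$ on $[\rho_0,\frac12]$ is at most $s^3\max(\rho,s)^{-2}$. For $h(\rho)=(\rho_0/\rho)^2U(\rho_0)+o(1)$, with a positive constant $o(1)$, we therefore have
$$U(\rho)\leq h(\rho)+C\int_{\rho_0}^{1/2}\frac{s^3}{\max(\rho,s)^2}\,U(s)\sup|F|\,ds.$$
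Since $s^2\max(\rho,s)^{-2}h(s)\leq h(\rho)$, this implies $U\leq2h$ for small $\eps_2$. As $m\sim\rho^2U^{3/2}$, we obtain \eqref{eq:outward}.

\step{Step 5: Sharp decay on the slices.}
Let $R=\sqrt{\bar\la}$ and
$$\cD_j=\int_{I''\times B_{2R}}|Z|^2+\rho^2|F|^2.$$
For $z\in I'$, let $F^z$ be the curvature of the restriction of $A$ to the Euclidean annulus $\{z\}\times\{2\bar\la\leq\rho\leq R\}$, and let $\tau_z=\|\rho\,d_A^*F^z\|_{L^2}$.

The Yang--Mills equation gives $|d_A^*F^z|\leqs|\na Z|+\rho|F|+\rho^2|\na F|$. As in \eqref{eq:jacobi}, we have $|\Delta Z|\leqs|F||Z|+|F|+\rho|\na F|$. The Caccioppoli inequalities for $Z$ and $F$ on balls of radius $\rho/4$ hence show that
\begin{equation}\label{eq:tau}
\int_{I'}\tau_z^2\,dz\leqs\cD_j.
\end{equation}

We view the annulus as a cylinder with coordinate $s=\log\rho$ and use the gauge and the notation of Lemma \ref{lem:gauge}. Let
$$\cF(s)^2=\int_s^{\log R}\|F^z\|^2,\qquad m_z=\|F^z(\log R)\|.$$
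By \eqref{eq:decay}, the curvature on $[s,\log R]\times S^3$ is bounded by $\beta(s)=C\eps_2(\bar\la e^{-s})^{1/2}$. We pair the identity $F^z=d_AA-\frac12[A\wedge A]$ with $F^z$ and integrate by parts. As $\|a\|\leq\frac12\|da\|$, the boundary term at $s$ is at most
$$\|\iota_{\partial_s}F^z\|\,\|a\|\leq(\tfrac14+C\beta)\|F^z\|^2.$$
Consequently
$$(1-C\beta)\cF^2\leq-(\tfrac12+C\beta)\cF\cF'+Cm_z^2+C\tau_z\cF.$$
As long as $\cF>m_z$, this gives $\cF'\leq-(2-C\beta)\cF+C(m_z+\tau_z)$. Both $\int\beta\,ds$ and the initial value of $\cF$ are bounded, so
$$\cF(\log\rho)\leqs(\bar\la/\rho)^2+m_z+\tau_z.$$

We take $\rho=R/K_0$ for a large constant $K_0$, square, and integrate against $\psi^6dz$. The remaining components $Z$ of $F$ are controlled by $\cD_j$. With \eqref{eq:tau} we thus find a radius $\rho_0\in[R/K_0,2R/K_0]$ such that
$$m(\rho_0)\leq C\big(K_0^2\bar\la+m(R)+\cD_j^{1/2}\big),$$
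with $C$ independent of $K_0$. On the other hand, \eqref{eq:outward} gives $m(R)\leq CK_0^{-1}m(\rho_0)+o(1)\bar\la$. Fixing $K_0$ sufficiently large, we conclude that
$$m(R)\leqs\bar\la+\cD_j^{1/2}.$$

\step{Step 6: Conclusion.}
A second application of \eqref{eq:outward} gives, for $\rho\sim KR$,
$$m(\rho)^2\leq\big(CK^{-2}+o(1)K^4\big)\big(\bar\la^2+\cD_j\big).$$
We have $\la\sim\bar\la$ on $I''$, and for large $K$ the domain of integration of $\cD_j$ lies in $\{\chi=1\}$. Undoing the rescaling and summing over $j$ therefore yields
$$\cR\leq\big(CK^{-2}+o(1)K^4\big)(\cL+\cD+\cQ).$$
We choose first $K$ large and then $\delta$ small. Together with \eqref{eq:hardy} this forces $\cL=0$, in contradiction to Step 2.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:finite}}\label{app}

The argument combines a Phragm\'en--Lindel\"of principle, as used for Dulac maps by Ilyashenko \cite{Ilyashenko} and by Kaiser, Rolin and Speissegger \cite{KRS}, with the Weierstrass elimination of Denef and van den Dries \cite{DvdD}. The passage from curves to a gradient inequality follows the idea of Kurdyka \cite{Kurdyka}. The notation of this appendix is independent of Sections \ref{sec:proof}--\ref{sec:sing}.

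\subsection{Points and arcs}
Let $\cA=\cA_{n,m}$ be the ring of germs at $(x,T)=(0,\infty)$ of the functions
$$e^{N(T_1+\dots+T_m)}\,\Psi(x,w_1(T_1),\dots,w_m(T_m)),$$
where $N\geq0$ is an integer, $w_j\in\cW$ and $\Psi$ is real analytic near $0$. It contains $T_j$ and $e^{\pm T_j}$ and is closed under differentiation. Its elements are holomorphic for small complex $x$ and $T_j$ in a wide set.

We fix a non-principal ultrafilter on $\N$. A sequence is said to have a property, such as lying in a given set, if the indices of the terms with this property form a set in the ultrafilter. Modulo equality in this sense, the real sequences form a real closed field $\R^*$. A \emph{point} is an element $p=(x,T)\in(\R^*)^{n+m}$ for which the $x_i$ are infinitesimal and the $T_j$ are positive and infinite.

A Hardy field is a field of real germs at $+\infty$ which is closed under differentiation. Its elements are eventually monotone. The continuous germs that are algebraic over it form a real closed Hardy field, and logarithms of positive elements can be adjoined \cite{Rosenlicht}. We call a Hardy field $H\supset\R$ \emph{regular} if it has the following two properties.
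\begin{itemize}
\item Each $h\in H\setminus\{0\}$ extends holomorphically to a wide set, and there is $a\in\R$ such that $h(t+s)/h(t)\to e^{as}$ as $t\to+\infty$, locally uniformly in $s\in\C$.
\item Each unbounded $h\in H$ eventually exceeds some iterated logarithm of $t$ in modulus.
\end{itemize}
In particular, every element of a regular field is $O(e^{Ct})$ for some $C$.

\begin{lemma}\label{lem:closure}
The real closure of a regular field $H$ is regular.
\end{lemma}

\begin{proof}
Let $\xi\neq0$ be algebraic over $H$. The discriminant of its minimal polynomial has no zeros on a simply connected wide set, so $\xi$ extends holomorphically. Two terms of this polynomial have comparable size, so $\zeta=\xi^l/h\to1$ for some $l\geq1$ and $h\in H$.

We normalise an equation for $\zeta$ over $H$ so that its coefficients $c$ are bounded and one of them is $1$. Then $c(t+s)\to c(\infty)$ locally uniformly. Hence $\zeta(t+s)$ approaches the finite set formed by $\infty$ and the roots of a non-zero polynomial. By continuity in $s$ it tends to $1$, and both properties follow for $\xi$.
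\end{proof}

An \emph{arc} is a germ of a curve $\gamma(t)$, tending to $(0,\infty)$ as $t\to+\infty$, for which all $f\circ\gamma$, $f\in\cA$, lie in one regular field. We also require that $t=O(\max T_j)$ along $\gamma$ if $m\geq1$, and that $\gamma=O(e^{-t})$ if $m=0$.

\begin{prop}\label{prop:arcs}
Let $p$ be a point and let $\fp=\{f\in\cA:f(p)=0\}$.
\begin{enumerate}
\item[(a)] Given finitely many elements of $\cA$, there is a connected set, containing both $p$ and an arc, on which each of them has constant sign $+$, $-$ or $0$.
\item[(b)] Let $\cO\subset\R^*$ be a convex subring which contains all values $f(p)$, and let $\fm$ be its maximal ideal. Then there is a point $\tilde p\equiv p$ modulo $\fm$ such that $f(p)\in\fm$ implies $f(\tilde p)=0$.
\item[(c)] There are $f_1,\dots,f_l\in\fp$ such that every $f\in\fp$ is, near $p$, a linear combination of them with continuous coefficients.
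\end{enumerate}
\end{prop}

We first record a consequence. Choose $z=(z_1,\dots,z_c)$ in $\fp$ with independent differentials at $p$, where $c$ is maximal. Complete it by some of the coordinate functions $y$, so that $J=\det d(y,z)$ does not vanish at $p$.

By (a), each set $\{z=0,\ b_1>0,\dots,b_r>0\}$ with $b_i\in\cA$ which contains $p$ has a component $Y$ containing $p$ and an arc. We always include $J^2$ among the $b_i$, as well as functions which keep the closure of $Y$ inside the domains of all functions involved. Then $Y$ is a connected analytic manifold of dimension $n+m-c$. We call it a \emph{stratum} of $p$. The strata form a filter base.

\emph{Each $f\in\fp$ vanishes on all sufficiently small strata.} Indeed, maximality of $c$ shows that the vector fields $J\partial_{y_i}$ of the chart $(y,z)$ preserve $\fp$. By (c), the functions $f_1,\dots,f_l$ then solve a linear system of differential equations along $Y$ near $p$, and so vanish there. The claim follows by analytic continuation. This type of argument is taken from \cite{Wilkie}.

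\begin{proof}[Proof of Theorem \ref{thm:finite}]
In the coordinates $(x,1/T)$ the function $f$ is smooth on a compact box $[-\eps,\eps]^n\times[0,\eps]^m$. Let $\cG$ be the square of the length of its gradient. Since $T^2w_j'\in\cW$, the function $\cG$ has the same form as $f$.

Call a sequence in the box \emph{bad} if $f$ is positive and infinitesimal along it and $\sqrt\cG<\Gamma_k(f)$ for every $k$. If the theorem fails, then there is a bad sequence, possibly after replacing $f$ by $-f$. We move each of its terms to a minimum of $\cG$ on the corresponding level set of $f$. This gives a bad sequence in one open face of the box, along which $df\wedge d\cG=0$ on that face.

After translating the coordinates which have a finite limit, any sequence in this face is a point for some ring $\cA_{n',m'}$, and this ring contains $f$ and $\cG$. Among the bad sequences in the face with $df\wedge d\cG=0$, choose one, $p$, whose strata have minimal dimension. On a small stratum $Y$ we have $f>0$ and $df\wedge d\cG=0$. As $f(p)$ is infinitesimal, $f$ is not constant on any stratum, so we can also assume that $df|_Y$ has no zeros. Then $\cG$ is constant on the components of the level sets of $f|_Y$.

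Suppose that $\dim Y\geq2$. We may take the defining functions $b_i$ of $Y$ to be bounded. The positive function $\beta=\prod b_i\prod e^{-T_j}$ then has compact superlevel sets in $Y$. After multiplying it by a suitable $2+x_i$ or $e^{-T_j}$ if necessary, we have $d\beta\wedge df\not\equiv0$ on $Y$.

Move each term of $p$ to a maximum of $\beta$ on its component of the level set of $f|_Y$. The new sequence is bad and lies in the proper analytic subset $\{d\beta\wedge df=0\}$ of $Y$. The functions defining this set belong to the ring attached to the new sequence, so its small strata lie in this set too. This contradicts minimality.

Thus $Y$ is a curve on which $f$ is strictly monotone. It contains an arc along which $f\to0$, so $p$ lies on every tail of this arc. On the arc let $\sigma=\sum|x_i|+\sum1/T_j$, in the coordinates of $\cA_{n',m'}$. All summands are eventually non-increasing, so $|f'|\leqs\sqrt\cG\,|\sigma'|$.

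Regularity shows that $f\geq e^{-Ct}$ and that $1/\sigma$ exceeds an iterated logarithm. Hence $\sigma=o(1/L_k(f))$ for some $k$. By l'H\^opital's rule in a Hardy field containing these germs, $\sigma'=o(|f'|/\Gamma_k(f))$. Therefore $\sqrt\cG\geq\Gamma_k(f)$ on a tail of the arc, and $p$ is not bad.
\end{proof}

\subsection{Proof of Proposition \ref{prop:arcs}}
We use induction on $m$, simultaneously for all $n$. For $m=0$ we have $\cA=\R\{x\}$. Part (a) follows from the local finiteness of the components of semianalytic sets and the curve selection lemma, using the field of convergent Laurent series in $e^{-t}$. Part (c) holds because $\R\{x\}$ is Noetherian. Part (b) follows from the argument in Step 5 below, applied to the rings $\R\{x_1,\dots,x_c\}$. Let now $m\geq1$.

\step{Step 1: Removing the largest variable.}
Suppose that $T_1(p)\geq T_j(p)$ for all $j$, and let $a_j\in[0,1]$ be the real number infinitely close to $T_j/T_1$. We introduce new coordinates. We keep $x$ and replace $T_1$ by $x_0=1/T_1$. For $j\geq2$ we write $T_j-a_jT_1$ as a real constant plus an infinitesimal coordinate if it is finite at $p$, and otherwise as $\pm T_j'$ with $T_j'(p)$ positive and infinite.

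Then $p$ is a point for a ring $\cA'=\cA_{n',m'}$ with $m'<m$, and each $x_0T_j'$ is infinitesimal at $p$. Set
$$t=T_1,\qquad\mu=e^{-t},\qquad\rho=t\exp\Big(\sum T_j'\Big).$$
We call an element of $\R^*$ \emph{flat} if it is smaller in modulus than every negative power of $\rho(p)$.

Apply (b) for $\cA'$, with the convex ring generated by $\rho(p)$. We obtain a point $q$ such that $q-p$ is flat and no element of $\cA'$ has a non-zero flat value at $q$. From now on $z$, $y$, $J$ and $Y$ refer to $q$ and $\cA'$. Let $K$ be the field of germs along the strata of the quotients $f/b$ with $f,b\in\cA'$ and $b(q)\neq0$. On some stratum, any given non-zero element of $K$ has constant sign and lies in modulus between $\rho^{-N}$ and $\rho^N$ for some $N$.

The derivatives of $(y,z)$ are bounded by powers of $|\rho|$, also at complex arguments. Where $1/J$ obeys such a bound, the inverse function theorem gives a holomorphic map $\Phi(q',v)$, defined for $|v|<|\rho(q')|^{-N}$ with a fixed $N$, such that
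$$(y,z)(\Phi(q',v))=(y,z)(q')+v,\qquad|\Phi(q',v)-q'|\leq|\rho|^C|v|.$$
Moving $q$ by a flat amount inside its strata changes none of the above properties. We may thus assume that $p=\Phi(q,(0,\zeta))$ with $\zeta\in(\R^*)^c$ flat.

\step{Step 2: Complex neighbourhoods of the strata.}
An arc $\gamma$ for $\cA'$ is \emph{admissible} if it lies in $\{z=0,\ J\neq0,\ x_0>0\}$ and each $x_0T_j'$ tends to zero along it. Every stratum contains such an arc. To see this, apply (a) after adding the $x_0T_j'$ as further infinitesimal coordinates.

Let $\tau$ be the parameter of an admissible arc. Then $t/\tau\to\infty$, and so $t'(\tau)\to\infty$ since we work in a Hardy field. Regularity, applied to $t'$, gives $t(\tau+s/t'(\tau))-t(\tau)\to s$ locally uniformly in $s\in\C$. The inverse function hence extends to a wide set and satisfies $\tau(t+s)-\tau(t)\to0$.

We use $t$ as the parameter from now on. As $t=O(e^{C\tau})$, the field of $\gamma$ becomes a regular field $H_\gamma$ in which $h(t+s)/h(t)\to1$ for all $h\neq0$. As $e^\tau=O(\rho^C)$, its elements are bounded by powers of $\rho$.

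An open subset $V$ of the complex manifold $\{z=0,\ J\neq0\}$ is \emph{large} if it contains a stratum $Y$ with the following property. For every admissible arc $\gamma$ in $Y$, the set $V$ contains the points
\begin{equation}\label{eq:tube}
\Phi\big(\gamma(t),(e^{-t}v,0)\big)
\end{equation}
for all complex $v$ with $|v|<1$ and all $t$ in some wide set.

Large sets form a filter, and the component of a large set which contains $Y$ is large. By the properties of $H_\gamma$, each of the following holds on a large set.
\begin{itemize}
\item A given element of $K\setminus\{0\}$ is holomorphic and lies in modulus between two powers of $|\rho|$.
\item $N<|\rho|<|\mu|^{-1/N}$, for given $N$.
\item The infinitesimal coordinates lie in a given disc, and all $T_j$ and $T_j'$ lie in a given wide set.
\end{itemize}

\step{Step 3: Gevrey maps.}
Let $h$ be a holomorphic map from a large set into a complexified Banach space, real on a stratum. We call $h$ \emph{Gevrey} if there are such maps $h_\al$, $\al\in\R$, of which only finitely many are non-zero below any bound, such that on one large set and for all integers $N\geq1$
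\begin{equation}\label{eq:gevrey}
\sum_{\al\leq N}\|h_\al\|\leq|N\rho|^{CN},\qquad\Big\|h-\sum_{\al\leq N}h_\al\mu^\al\Big\|\leq|N\rho|^{CN}|\mu|^N.
\end{equation}
This class is closed under sums and under multiplication by real powers of $\mu$ and by elements of $K$. It has two further properties.

\emph{Composition.} Let $\Psi$ be analytic near $0$, and let $h$ have exponents $\al\geq0$ and sufficiently small $h_0$. Then $\Psi(h)$ is Gevrey, and its expansion is obtained by formal substitution.

Indeed, for $r=|N\rho|^{-C'}$ with $C'$ large, the sum $\sum_{0<\al\leq N}\|h_\al\|r^\al$ is uniformly small. Expanding $\Psi$ at $h_0$ thus turns $\Psi(\sum_{\al\leq N}h_\al\mu^\al)$ into a series $\sum g_\al\mu^\al$ with $\sum\|g_\al\|r^\al\leq C$. Its coefficients with $\al\leq N$ are independent of $N$. This gives the first estimate in \eqref{eq:gevrey}, and the second where $|\mu|\leq r$. Where $|\mu|>r$, the second follows from the first and the boundedness of $\Psi(h)$. In particular, bounded bilinear products of Gevrey maps are Gevrey.

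\emph{Quasianalyticity.} If all $h_\al$ vanish, then $h=0$ on a large set.

To see this, we evaluate $h$ on \eqref{eq:tube} for fixed $v$ and choose $N$ to be a small power of $1/|\mu|$. This gives the bound $\exp(-e^{c\Rea t})$ on half-strips of arbitrary width, with a fixed $c>0$. By the Phragm\'en--Lindel\"of principle, such a function vanishes if the width exceeds $\pi/c$. Thus $h$ vanishes on an open subset of a connected large set, and hence on all of it.

\step{Step 4: Weierstrass division.}
Let $\cR_c$ be the ring of germs of functions $h(q',z)$, $z\in\C^c$, with the following two properties.
\begin{itemize}
\item For large $N$, the map $q'\mapsto h(q',\rho(q')^{-N}\cdot)$ is Gevrey, with values in the bounded holomorphic functions on the unit polydisc.
\item The Taylor coefficients at $z=0$ of all $h_\al$ have the form $f/b^l$. Here the functions $f\in\cA'$ have a common domain, and $b$ is a single element of $\cA'$ with $b(q)\neq0$.
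\end{itemize}
In particular $h_\al\in K[[z]]$. We define $\cR_{c-1},\dots,\cR_0$ in the same way.

For $f\in\cA$ the function $f(\Phi(q',(0,z)))$ lies in $\cR_c$. For $f\in\cA'[t]$ this is clear, with $0$ as the only exponent and $b=x_0J$. The function $e^{\pm T_j}$ is $\mu(q')^{\mp a_j}$ times an element with the only exponent $0$. If $a_j>0$, then $w_j(T_j)$ is Gevrey with positive exponents, by \eqref{eq:W}. The remaining arguments of $\Psi$ are small and have exponent $0$, so we can compose. The resulting coefficients are derivatives of $\Psi$ in fixed directions, evaluated at these remaining arguments, times coefficients of the previous kind. They therefore have the required form.

A monic polynomial in $z_c$ over $\cR_{c-1}$ is \emph{distinguished} if its other coefficients $h$ have exponents $\al\geq0$ and satisfy $h_0(q',0)=0$. We claim that, after a real linear change of $z$, any finitely many non-zero elements of $\cR_c$ are units times distinguished polynomials. Moreover, these units have constant sign for $q'$ in a small stratum and $|z|<\rho^{-N}$, and we can divide by distinguished polynomials with remainder.

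By quasianalyticity, a non-zero $h$ has a first non-zero coefficient in $K[[z]]$. After a generic linear change, and after dividing by a power of $\mu$ and an element of $K$, this coefficient is $h_0$ and satisfies $h_0(q',0,z_c)=z_c^d+O(z_c^{d+1})$. Substitute $z_c=\rho^{-N}v_c$ and $z_i=\rho^{-N'}v_i$ for $i<c$, with $N'\gg N\gg1$. Then
$$\rho^{Nd}h=v_c^d+e,$$
where $e$ is Gevrey, has exponents $\al\geq0$ and satisfies $\|e_0\|\leq|\rho|^{-1}$.

On bounded holomorphic functions, division with remainder by $v_c^d+e$ is a bounded operator, given by a Neumann series in $e$. By Step 3, each $g\in\cR_c$ can thus be written as $g=uh+r$ with Gevrey $u$ and $r$, where $r$ is a polynomial of degree less than $d$ in $z_c$. The same identity holds for the expansions. By uniqueness of formal Weierstrass division, the Taylor coefficients of $u_\al$ and $r_\al$ are polynomials in those of $g$ and $h$. Hence $u,r\in\cR_c$.

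For $g=z_c^d$ the polynomial $uh$ is distinguished, and $u$ is close to $1$ and so is a unit. This proves the claim. As in the classical case, it follows that $\cR_0$ is a field and, by induction on $c$, that $\cR_c$ is Noetherian.

Steps 3 and 4 apply equally along a single admissible arc $\gamma$, with wide sets in place of large sets and with Taylor coefficients in $H_\gamma$. We call the resulting rings $\cR_c^\gamma$. Every $f\in\cA$ defines an element of $\cR_c^\gamma$. Because of the common denominator, a given element of $\cR_c$ restricts to $\cR_c^\gamma$ for all admissible arcs in a small stratum.

The field $\cR_0^\gamma$ is closed under $d/dt$ by Cauchy's estimate. On half-strips its non-zero elements have the form $h_\al e^{-\al t}(1+o(1))$ with $h_\al\in H_\gamma$. It is therefore regular, and so is its real closure $\hat H_\gamma$, by Lemma \ref{lem:closure}.

\step{Step 5: Proof of (c) and (b).}
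The image of $\fp$ generates a finitely generated ideal of $\cR_c$. As $(q',z)$ are local coordinates near $p$, this proves (c).

For (b), note that $\cO$ contains $1/\mu(q)$, and hence the values of all elements of $\cR_c$ at flat arguments over $q$. We show by induction on $c$ that for each flat $\zeta$ there is $\tilde\zeta\equiv\zeta$ modulo $\fm$ such that
$$h(q,\zeta)\in\fm\quad\Longrightarrow\quad h(q,\tilde\zeta)=0\qquad\text{for all }h\in\cR_c.$$
The point $\tilde p=\Phi(q,(0,\tilde\zeta))$ is then as required.

If no non-zero $h$ has its value in $\fm$, as is the case for $c=0$, we take $\tilde\zeta=\zeta$. Otherwise, after a linear change, some distinguished polynomial $P$ has its value in $\fm$. Let $\tilde\zeta'$ be given by the induction hypothesis for the first $c-1$ variables. By the mean value theorem, passing from $\zeta'$ to $\tilde\zeta'$ changes no value modulo $\fm$.

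The values of $\cR_{c-1}$ at $(q,\tilde\zeta')$ are zero or units of $\cO$. They thus generate a subfield of $\cO$, whose real closure $F$ lies in $\cO$ by convexity. Because of $P$, the class of $\zeta_c$ in the ordered field $\cO/\fm$ is algebraic over the real closed image of $F$. It is therefore the class of some $\tilde\zeta_c\in F$. Every polynomial in $\cR_{c-1}[z_c]$ whose value at $\zeta$ lies in $\fm$ then has its value at $\tilde\zeta$ in $F\cap\fm=\{0\}$. Division by $P$ gives the claim for all $h$.

\step{Step 6: Proof of (a).}
We prove the following statement by induction on $c$. Let finitely many $h_i\in\cR_c$, a flat $\zeta$, a stratum $Y$ and a number $N$ be given. Then there is a connected set
$$D\subset\{(q',z):q'\in Y,\ |z|<\rho^{-N}\}$$
which contains $(q,\zeta)$ and on which the $h_i$ have constant sign. Moreover, $D$ contains a curve $(\gamma,\sigma)$ such that $\gamma$ is admissible, the $h_i$ restrict to $\cR_c^\gamma$, the function $\sigma$ decays exponentially in $t$, and $h(\gamma,\sigma)\in\hat H_\gamma$ for every $h\in\cR_c^\gamma$.

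For $c=0$ a small stratum has these properties. For $c\geq1$, Step 4 allows us to assume that the $h_i$ are distinguished. Let $P=z_c\prod h_i$.

Cylindrical decomposition \cite[Section 2.3]{BCR} provides finitely many polynomials in the coefficients of the $h_i$ with the following property. Over any connected set on which these have constant sign, the real roots of $P$ are continuous functions $\xi_1<\dots<\xi_l$, and each $h_i$ has constant sign on each of their graphs and on each band bounded by them.

We apply the induction hypothesis to these polynomials and to the coefficients themselves. We choose the data so small that all roots of $P$ are less than $\frac12\rho^{-N}$ in modulus over the resulting set $D'$. Let $D$ be the graph or band over $D'$ which contains $(q,\zeta)$, cut off at $|z_c|<\rho^{-N}$. It is connected.

Over the curve in $D'$, the roots $\xi_i$ belong to $\hat H_\gamma$. If $D$ is a graph, we let $\sigma_c$ be the corresponding root. If $D$ lies between two roots, we let $\sigma_c$ be a root of $\partial_{z_c}P$ between them, which exists by Rolle's theorem in $\hat H_\gamma$. For the two outer bands we take $\xi_1-\mu$ or $\xi_l+\mu$.

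In each case $\sigma_c\in\hat H_\gamma$ is a root of a distinguished polynomial, so it decays exponentially. Division by this polynomial in $\cR_c^\gamma$ shows that $h(\gamma,\sigma)\in\hat H_\gamma$ for all $h\in\cR_c^\gamma$. This completes the induction.

Finally, we apply this statement to the given elements of $\cA$ and map $D$ by $(q',z)\mapsto\Phi(q',(0,z))$. The image is connected and contains $p$. The image of $(\gamma,\sigma)$ tends to $(0,\infty)$ and satisfies $T_1=t+o(1)$, so it is an arc with field $\hat H_\gamma$. This proves (a).\qed

\begin{thebibliography}{99}

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{CP} R.~Caniato and D.~Parise, \emph{Almost minimizing Yang--Mills fields: log-epiperimetric inequality, non-concentration, and uniqueness of tangents}, preprint, 2024.

\bibitem{DvdD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).

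\bibitem{Feehan} P.~Feehan, \emph{Discreteness for energies of Yang--Mills connections over four-dimensional manifolds}, arXiv:1505.06995.

\bibitem{Ilyashenko} Yu.~Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.

\bibitem{JLY} W.~Jiang, C.~Li and W.~Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.

\bibitem{KRS} T.~Kaiser, J.-P.~Rolin and P.~Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. 636 (2009).

\bibitem{Kurdyka} K.~Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).

\bibitem{MRS} A.~Malchiodi, M.~Rupflin and B.~Sharp, \emph{\Loj{} inequalities near simple bubble trees}, arXiv:2007.07017.

\bibitem{Nakajima} H.~Nakajima, \emph{Compactness of the moduli space of Yang--Mills connections in higher dimensions}, J. Math. Soc. Japan 40 (1988).

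\bibitem{PR} M.~Petrache and T.~Rivi\`ere, \emph{The resolution of the Yang--Mills Plateau problem in super-critical dimensions}, Adv. Math. 316 (2017).

\bibitem{Price} P.~Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta Math. 43 (1983).

\bibitem{Rosenlicht} M.~Rosenlicht, \emph{Hardy fields}, J. Math. Anal. Appl. 93 (1983).

\bibitem{Rupflin} M.~Rupflin, \emph{\Loj{} inequalities for almost harmonic maps near simple bubble trees}, arXiv:2101.05527.

\bibitem{Rupflin2} M.~Rupflin, \emph{Low energy levels of harmonic maps into analytic manifolds}, arXiv:2303.00389.

\bibitem{Simon} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{TaoTian} T.~Tao and G.~Tian, \emph{A singularity removal theorem for Yang--Mills fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004).

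\bibitem{Taubes} C.~Taubes, \emph{A framework for Morse theory for the Yang--Mills functional}, Invent. Math. 94 (1988).

\bibitem{Tian} G.~Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).

\bibitem{Topping} P.~Topping, \emph{Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow}, Ann. of Math. 159 (2004).

\bibitem{Uhlenbeck} K.~Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. 83 (1982).

\bibitem{WaldronYM} A.~Waldron, \emph{Long-time existence for Yang--Mills flow}, Invent. Math. 217 (2019).

\bibitem{WaldronS2} A.~Waldron, \emph{\Loj{} inequalities for maps of the 2-sphere}, arXiv:2312.16686.

\bibitem{WY} A.~Waldron and H.~Yin, \emph{The Yang--Mills equation near instanton-anti-instanton configurations}, arXiv:2604.15200.

\bibitem{Wilkie} A.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).

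\bibitem{Yang} B.~Yang, \emph{The uniqueness of tangent cones for Yang--Mills connections with isolated singularities}, Adv. Math. 180 (2003).

\end{thebibliography}
\end{document}
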